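\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{problem}{Problem}
\numberwithin{equation}{section}
\newcommand{\K}{\mathbb K}
\newcommand{\tn}[1]{|\!|\!|\,#1\,|\!|\!|}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\title{The atomic space problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct an infinite-dimensional quasi-Banach space in which every infinite-dimensional linear subspace is dense. More generally, every separable Banach space is isomorphic to the quotient of a quasi-Banach space by its smallest closed infinite-dimensional subspace.
\end{abstract}
\maketitle

\section{Introduction}

The Hahn--Banach theorem gives every infinite-dimensional Banach space many proper closed subspaces of infinite dimension. Without local convexity it is not clear that there is even one. An infinite-dimensional F-space with no such subspace is called \emph{atomic}. The question whether atomic spaces exist goes back to Pe\l czy\'nski, around 1960 (see \cite{Re}). For quasi-Banach spaces it is recorded as open in \cite{K95} and in the survey \cite{K03}.

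The closest earlier results are due to Reese and to Kalton. Reese \cite{Re} built an F-space containing finite-dimensional subspaces $V_n$, with $\dim V_n\to\infty$, such that vectors $x_n\in V_n$ have dense span as soon as infinitely many of them are nonzero. Kalton \cite[Theorem 1.1]{K95} solved the basic sequence problem by constructing a quasi-Banach space $X$ and a line $L\subset X$ such that $X/L\cong\ell_1$ and every closed infinite-dimensional subspace contains $L$. He also showed that $L$ can have any finite dimension \cite[Theorem 5.5]{K95}. He expected atomic spaces to exist, but left open whether his example would lead to one.

We show that $L$ can be infinite-dimensional, that $\ell_1$ can be replaced by any separable Banach space, and that the failure of the triangle inequality can be as slight as one wishes. The scalar field $\K$ is either $\mathbb R$ or $\mathbb C$. Throughout, we fix arbitrary numbers $\phi(n)>1$, $n\ge2$, with $\phi(n)\to\infty$, and consider the condition
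\begin{equation}\label{phi}
\|x_1+\dots+x_n\|\le\phi(n)\bigl(\|x_1\|+\dots+\|x_n\|\bigr)\qquad(n\ge2).
\end{equation}

\begin{theorem}\label{main}
Let $Z$ be a separable Banach space, possibly $\{0\}$. There is a separable quasi-Banach space $X$ satisfying \eqref{phi}, with a closed infinite-dimensional subspace $L$, such that:
\begin{enumerate}
\item every closed infinite-dimensional subspace of $X$ contains $L$;
\item $X/L$ is isomorphic to $Z$.
\end{enumerate}
\end{theorem}

By (1), the space $L$ is atomic. This settles the atomic space problem.\footnote{The abstract of \cite{F} announces that no atomic quasi-Banach space exists. We have seen only the abstract. Its assertion is incompatible with Theorem \ref{atomic}.}

\begin{theorem}\label{atomic}
There is an infinite-dimensional quasi-Banach space, satisfying \eqref{phi}, in which every infinite-dimensional linear subspace is dense.
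\end{theorem}

The assumptions on $\phi$ are optimal. If $\phi(n)=1$ for some $n\ge2$, or if $\phi$ is bounded along a subsequence, then \eqref{phi} forces local convexity.

The construction also determines the operators on these spaces. An operator will always mean a bounded linear map.

\begin{theorem}\label{ops}
The spaces in Theorem \ref{main} can be chosen so that:
\begin{enumerate}
\item if $G\subset X$ is a finite-dimensional subspace, every operator $L\to X/G$ is a scalar multiple of the natural map;
\item every operator from a Banach space into $X$ is compact;
\item every operator on $X$ is a scalar multiple of the identity plus a compact operator.
\end{enumerate}
\end{theorem}

The proof has two parts. First we build a twisted sum $Y$ of a Hilbert space $E$ and $\ell_1$ in which a closed subspace contains all of $E$ unless the quotient map onto $\ell_1$ is compact on it. This requires simultaneous control of infinitely many scalar quasilinear maps, which we obtain by choosing signs at random. Then we pass to a quotient of $Y$ that identifies each $\xi\in E$ with $T\xi$, where $T:E\to Y$ is a small compact operator. The identification removes the exceptional subspaces, and if $T$ has dense range the quotient is atomic.

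The scalar maps are modelled on Kalton's. From \cite{K95} we take the use of indicators of sequence spaces, and the idea of making one part of a vector special while the remaining part is not. Special sequences are defined by the coding of Maurey and Rosenthal \cite{MR}, applied to asymptotic sets as by Gowers and Maurey \cite{GM}. We do not need the Gowers--Maurey space. The only deep result used in the proofs is the theorem of Odell and Schlumprecht \cite{OS} stated below as Theorem \ref{OS}.

\section{Plan of the construction}

In this section we state the properties of the twisted sum, which is built in Sections 3--5, and deduce Theorems \ref{main} and \ref{ops} from them.

We may assume that $\phi(2)\le2$. Then \eqref{phi} implies
\begin{equation}\label{geom}
\Bigl\|\sum_{i=1}^n x_i\Bigr\|\le\sum_{i=1}^n2^i\|x_i\|.
\end{equation}
Condition \eqref{phi} passes to subspaces and to quotients by closed subspaces. We use two standard facts about quasi-Banach spaces. A surjective operator is open, so bounded sequences lift to bounded sequences and convergent sequences to convergent ones. Also, every infinite-dimensional space contains a bounded sequence with no convergent subsequence.

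Given positive integers $N_m$, an \emph{array} is a family $(y_{m,j})$ indexed by $m\ge1$ and $1\le j\le N_m$. We put $\theta_m=1/(m!\,N_m)$.

\begin{theorem}\label{tw}
Let $E$ be a separable Banach space and $(d_m)$ a sequence of unit vectors in $E$. There are a separable quasi-Banach space $Y$ satisfying \eqref{phi} and containing $E$ isomorphically, a surjective operator $\pi:Y\to\ell_1$ with kernel $E$, and positive integers $N_m$, with the following properties.
\begin{enumerate}
\item[(a)] For every bounded array $(y_{m,j})$ in $Y$ there is a bounded scalar sequence $(\alpha_m)$ such that
\[
\theta_m\sum_jy_{m,j}-\alpha_md_m\longrightarrow0 .
\]
\item[(b)] Suppose $(y_n)$ is bounded in $Y$ and $(\pi y_n)$ has no convergent subsequence. Let $\Gamma$ be the absolutely convex hull of $(y_n)$. Then some fixed multiple of $\Gamma$ contains a bounded array $(y_{m,j})$ such that
\[
\theta_m\sum_jy_{m,j}-d_m\longrightarrow0 .
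\]
\end{enumerate}
\end{theorem}

We apply this with $E=\ell_2$, choosing $(d_m)$ so that every unit vector of $E$ is the limit of a subsequence.

Let $Z$ be a separable Banach space. Composing surjections $\ell_1\cong\ell_1\oplus\ell_1\to\ell_1\to Z$, where the middle map is a coordinate projection, we find a closed \emph{infinite-dimensional} subspace $F\subset\ell_1$ with $\ell_1/F\cong Z$. Put $Y_1=\pi^{-1}(F)$, and let $(g_k)$ be dense in the unit ball of $Y_1$. For $\delta>0$ define
\[
T:E\to Y_1,\qquad T\xi=\delta\sum_{k=1}^\infty4^{-k}\xi(k)g_k .
\]
By \eqref{geom} the series converges uniformly on the unit ball of $E$. Hence $T$ is compact, and its range is dense in $Y_1$. Fix $\delta$ so small that $\|T\xi\|\le\frac14\|\xi\|$, both sides being measured in $Y$. From $\|\xi\|\le2\|\xi-T\xi\|+2\|T\xi\|$ we get
\begin{equation}\label{below}
\|\xi\|\le4\|\xi-T\xi\|\qquad(\xi\in E).
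\end{equation}
Thus $M=\{\xi-T\xi:\xi\in E\}$ is a closed subspace of $Y_1$. We define
\[
X=Y/M,\qquad L=Y_1/M,
\]
and let $q:Y\to X$ be the quotient map. Since $q\xi=qT\xi$ for $\xi\in E$, the space $q(E)$ is dense in $L$.

\begin{lemma}\label{comp}
Let $(y_n)$ be bounded in $Y$. Then $(qy_n)$ has a convergent subsequence if and only if $(\pi y_n)$ has one.
\end{lemma}

\begin{proof}
Each of $q$ and $\pi$ is compact on the kernel of the other. For $q$ this follows from $q|_E=qT$. For $\pi$ it follows from $\pi(\xi-T\xi)=-\pi T\xi$ and \eqref{below}.

Suppose, after passing to a subsequence, that $(\pi y_n)$ converges. Choose a convergent sequence $(y_n')$ with $\pi y_n'=\pi y_n$. Then $(y_n-y_n')$ is a bounded sequence in $\ker\pi$, so its image under $q$ has a convergent subsequence. Hence so does $(qy_n)$. The converse follows by exchanging $q$ and $\pi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
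The space $X$ is separable and satisfies \eqref{phi}. The subspace $L$ is closed, and $X/L\cong Y/Y_1\cong\ell_1/F\cong Z$. Take a bounded sequence in $F$ with no convergent subsequence and lift it to a bounded sequence in $Y_1$. By Lemma \ref{comp}, its image in $L$ has no convergent subsequence. Hence $L$ is infinite-dimensional.

Let $X_0\subset X$ be closed and infinite-dimensional, and put $Y_0=q^{-1}(X_0)$. There is a bounded sequence $(y_n)$ in $Y_0$ such that $(qy_n)$ has no convergent subsequence. By Lemma \ref{comp}, Theorem \ref{tw}(b) applies to $(y_n)$, and it gives $\dist(d_m,Y_0)\to0$. Since $Y_0$ is closed, the choice of $(d_m)$ yields $E\subset Y_0$. Also $M\subset Y_0$, so $T(E)\subset E+M\subset Y_0$. Therefore $Y_1\subset Y_0$, that is, $L\subset X_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ops}]
(1) Let $S:L\to X/G$ be an operator and $\rho:Y\to X/G$ the natural surjection. Since $F$ is infinite-dimensional, Theorem \ref{tw}(b) provides a bounded array $(y_{m,j})$ in $Y_1$ with $\theta_m\sum_jy_{m,j}-d_m\to0$. Lift $(Sqy_{m,j})$ through $\rho$ to a bounded array in $Y$ and apply Theorem \ref{tw}(a). We obtain bounded scalars $\alpha_m$ with
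\[
Sqd_m-\alpha_m\rho d_m\longrightarrow0 .
\]
Passing to subsequences, we see that $Sq\xi\in\K\rho\xi$ for every $\xi\in E$. Thus $\rho\xi\mapsto Sq\xi$ is a well-defined linear map on $\rho(E)$ for which every nonzero vector is an eigenvector. Such a map is scalar, so $Sq=\lambda\rho$ on $E$ for some $\lambda\in\K$. As $q(E)$ is dense in $L$, (1) follows.

(2) Let $S$ be a noncompact operator from a Banach space with unit ball $B$ into $X$. Choose a bounded sequence $(y_n)$ in $Y$ such that $qy_n\in S(B)$ and $(qy_n)$ has no convergent subsequence. Lemma \ref{comp} allows us to apply Theorem \ref{tw}(b). Since $S(B)$ is absolutely convex, the resulting array satisfies
\[
q\Bigl(\theta_m\sum_jy_{m,j}\Bigr)\in\frac{C}{m!}\,S(B)
\]
for a constant $C$. Hence $qd_m\to0$, and so $q(E)=\{0\}$. This is impossible, because $q(E)$ is dense in $L$.

(3) If $S$ is an operator on $X$, then by (1) some $S-\lambda I$ vanishes on $L$. It factors through $X/L\cong Z$ and is compact by (2).
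\end{proof}

\section{Estimates for indicators}

Let $c_{00}$ be the space of finitely supported scalar sequences, $(e_i)$ its unit vectors, and $c_{00}^+$ its nonnegative cone. Operations on sequences are coordinatewise. We write $\langle u,f\rangle=\sum_{i\in\supp u}u(i)f(i)$, so $f$ need only be defined on $\supp u$. For nonzero vectors, $u<v$ means $\max\supp u<\min\supp v$. A \emph{normalized block sequence} is an infinite sequence $u_1<u_2<\cdots$ with $\|u_n\|_1=1$. For a map $\Phi$ from $c_{00}$ to a vector space, put
\[
\Delta_\Phi(u_1,\dots,u_n)=\sum_{i=1}^n\Phi(u_i)-\Phi\Bigl(\sum_{i=1}^nu_i\Bigr).
\]
We call $\Phi$ \emph{homogeneous} if $\Phi(\alpha u)=\alpha\Phi(u)$ for all $\alpha\in\K$. The symbol $\mathbb E$ denotes the average over all choices of signs $\varepsilon_i=\pm1$.

In this section we fix a lattice norm $\tn{\cdot}$ on the real finitely supported sequences such that
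\[
\|x\|_2\le\tn{x}\le\lambda\|x\|_2 .
\]
For $0\ne u\in c_{00}$, let $x_u$ maximize $\langle|u|,\log x\rangle$ among the $x\ge0$ with $\supp x\subset\supp u$ and $\tn x\le1$. By compactness and strict concavity, $x_u$ exists, is positive on $\supp u$, and is unique. It depends only on $|u|/\|u\|_1$. This is Gillespie's description \cite{G} of the Lozanovskii factorization \cite{Lo}. Differentiating at $x_u$ along the segment to another admissible point gives
\begin{equation}\label{euler}
\langle|u|,x/x_u\rangle\le\|u\|_1\tn x\qquad(x\in c_{00}^+);
\end{equation}
a general $x$ is first restricted to $\supp u$ and normalized. Put $h_u=(|u|/\|u\|_1)^{1/2}$. Then $\|h_u\|_2=1$, and by the Cauchy--Schwarz inequality \eqref{euler} also holds with $h_u$ and $\|\cdot\|_2$ in place of $x_u$ and $\tn\cdot$. Define
\[
\omega_u=\log(h_u/x_u)\ \text{ on }\supp u,\qquad\Phi(u)=\langle u,\omega_u\rangle,\qquad\Phi(0)=0 .
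\]
The map $\Phi$ is homogeneous. In the language of \cite{K95}, it is the difference of the indicators of the two norms. Lemmas \ref{centr} and \ref{delta}(1) below are variants of estimates in \cite{K92}; we give direct proofs.

If $r>0$ on $\supp u$, then $|\log r|\le\log(r+1/r)$ and Jensen's inequality give
\begin{equation}\label{jensen}
\langle|u|,|\log r|\rangle\le\|u\|_1\log\frac{\langle|u|,r\rangle+\langle|u|,1/r\rangle}{\|u\|_1}.
\end{equation}
Let $g(t)=t\log(1+1/t)$ and $g(0)=0$. This function is increasing and concave, and $g(t)\le\sqrt t$.

\begin{lemma}\label{centr}
If $|v|\le w\in c_{00}^+$ and $\|w\|_1=1$, then $|\Phi(v)-\langle v,\omega_w\rangle|\le2g(\|v\|_1)$.
\end{lemma}

\begin{proof}
We may assume $v\neq0$. By \eqref{euler},
\[
\langle|v|,x_v/x_w\rangle\le\langle w,x_v/x_w\rangle\le1,\qquad\langle|v|,x_w/x_v\rangle\le\|v\|_1 .
\]
So \eqref{jensen} gives $\langle|v|,|\log(x_v/x_w)|\rangle\le g(\|v\|_1)$. The same argument applies to $h_v/h_w$. Finally, $\omega_v-\omega_w=\log(h_v/h_w)-\log(x_v/x_w)$ on $\supp v$.
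\end{proof}

\begin{lemma}\label{delta}
For all $u_1,\dots,u_n\in c_{00}$:
\begin{enumerate}
\item $|\Delta_\Phi(u_1,\dots,u_n)|\le2\log(2n+2)\sum_i\|u_i\|_1$;
\item $\mathbb E|\Delta_\Phi(\varepsilon_1u_1,\dots,\varepsilon_nu_n)|\le4\sum_i\|u_i\|_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $t_i=\|u_i\|_1$ and $w=\sum|u_i|$. By homogeneity we may assume $\|w\|_1=\sum t_i=1$. For $|v|\le w$ let $b(v)=\Phi(v)-\langle v,\omega_w\rangle$. Then
\[
\Delta_\Phi(\varepsilon_1u_1,\dots,\varepsilon_nu_n)=\sum\varepsilon_ib(u_i)-b\Bigl(\sum\varepsilon_iu_i\Bigr).
\]
By Lemma \ref{centr}, the last term has modulus at most $2g(1)=2\log2$, and $|b(u_i)|\le2g(t_i)$. Concavity gives $\sum g(t_i)\le ng(1/n)=\log(n+1)$, which proves (1). For (2), note that
\[
\mathbb E\Bigl|\sum\varepsilon_ib(u_i)\Bigr|\le\Bigl(\sum|b(u_i)|^2\Bigr)^{1/2}\le\Bigl(4\sum t_i\Bigr)^{1/2}=2.\qedhere
\]
\end{proof}

\begin{lemma}\label{size}
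Suppose $\|u\|_1\le1$.
\begin{enumerate}
\item We have $|\Phi(u)|\le\|u\|_1\log(1+\lambda)$ and $|\Phi(u)|\le\tn{|u|^{1/2}}$.
\item If $\langle|u|^{1/2},x\rangle\le2\lambda^{-1}\tn x$ for all $x\in c_{00}^+$, then
\[
\Bigl|\Phi(u)-(\log\lambda)\sum_iu(i)\Bigr|\le2 .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume $t=\|u\|_1>0$. For $r=h_u/x_u$ we have
\[
\langle|u|,r\rangle\le t\tn{h_u}\le t\lambda,\qquad\langle|u|,1/r\rangle=\sqrt t\,\langle|u|^{1/2},x_u\rangle\le t .
\]
By \eqref{jensen}, $|\Phi(u)|\le t\log(1+\tn{h_u})$. This is at most $t\log(1+\lambda)$, and also at most $t\tn{h_u}=\sqrt t\,\tn{|u|^{1/2}}$. This proves (1).

In case (2) we have $\langle|u|,r/\lambda\rangle\le t$ and $\langle|u|,\lambda/r\rangle\le2\sqrt t$. Applying \eqref{jensen} to $r/\lambda$ gives
\[
\langle|u|,|\omega_u-\log\lambda|\rangle\le t\log(1+2/\sqrt t)\le2.\qedhere
\]
\end{proof}

\section{The Odell--Schlumprecht sets}

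We use the solution of the distortion problem in the following form; see \cite[Section 3]{OS}. The estimate with absolute values appears in the proof of Theorem 3.2, in the numbering of the arXiv version.

\begin{theorem}[Odell and Schlumprecht]\label{OS}
There are subsets $C_1,C_2,\dots$ of the unit sphere of real $\ell_2$ and numbers $\eta_k\to0$ such that each $C_k$ has distance zero from every closed infinite-dimensional subspace, and
\[
\langle|x|,|y|\rangle\le\eta_{\min(k,l)}\qquad(x\in C_k,\ y\in C_l,\ k\ne l).
\]
\end{theorem}

\begin{lemma}\label{sets}
For every $\eta>0$ there are sets $A_k\subset\{u\in c_{00}^+:\|u\|_1\le1\}$, $k\ge1$, such that:
\begin{enumerate}
\item if $0\le u\le v\in A_k$, then $u\in A_k$;
\item the convex hull of any normalized block sequence in $c_{00}^+$ meets every $A_k$;
\item $\langle\sqrt u,\sqrt v\rangle\le\eta$ whenever $u\in A_k$, $v\in A_l$ and $k\ne l$.
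\end{enumerate}
\end{lemma}

\begin{proof}
Discard finitely many $C_k$ and relabel, so that all $\eta_k\le\eta/3$. Let $A_k$ consist of those $u\ge0$ for which $u\le x^2$ for some finitely supported real $x$ with $\|x\|_2=1$ and $\dist(x,C_k)<\eta/3$. Then (1) and (3) are immediate. If $(w_n)$ is a normalized block sequence in $c_{00}^+$, then $(\sqrt{w_n})$ is orthonormal. Hence some finite combination $x=\sum a_n\sqrt{w_n}$ with $\sum a_n^2=1$ has $\dist(x,C_k)<\eta/3$. Thus $x^2=\sum a_n^2w_n\in A_k$.
\end{proof}

Call a set $V\subset\{v\in c_{00}:\|v\|_1=1\}$ \emph{rich} if it is invariant under multiplication by scalars of modulus one, and there is a normalized block sequence $(w_n)$ in $c_{00}^+$ each of whose finite convex combinations equals $|v|$ for some $v\in V$. So in a rich set we may prescribe the modulus of a vector, but not its signs. The signs will be needed for another purpose in Section 5.

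\begin{proposition}\label{scalar}
For every integer $N$ with $\log N\ge400$ there is a homogeneous map $\Phi_N:c_{00}\to\K$ such that, with $\Delta_N=\Delta_{\Phi_N}$:
\begin{enumerate}
\item $|\Phi_N(e_i)|\le1$ for all $i$;
\item $|\Delta_N(u_1,\dots,u_n)|\le6\log(\min(n,N))\sum_i\|u_i\|_1$ for all $u_1,\dots,u_n$;
\item $\mathbb E|\Delta_N(\varepsilon_1u_1,\dots,\varepsilon_nu_n)|\le4\sum_i\|u_i\|_1$ for all $u_1,\dots,u_n$;
\item every rich set contains vectors $v_1,\dots,v_N$ with
\[
|\Delta_N(v_1,\dots,v_N)|\ge\tfrac1{10}N\log N .
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Take the sets of Lemma \ref{sets} with $\eta=N^{-2}$. Let $\sigma$ be an injection into $\mathbb N$ of the set of finite sequences, including the empty one, of vectors in $c_{00}^+$ with rational coordinates. A sequence $z_1<\dots<z_N$ of such vectors is \emph{special} if
\[
z_j\in A_{\sigma(z_1,\dots,z_{j-1})}\qquad(1\le j\le N).
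\]
Define a lattice norm by
\[
\tn x=\max\Bigl\{\|x\|_2,\ \sup\sum_{j=1}^N\langle|x|,\sqrt{z_j}\rangle\Bigr\},
\]
the supremum being over all special sequences. Since $\|\sum\sqrt{z_j}\|_2\le\sqrt N$, Section 3 applies with $\lambda=\sqrt N$. Let $\Phi_N$ be the resulting map.

We have $\tn{e_i}=1$, so (1) follows from Lemma \ref{size}(1). Assertion (2) is trivial for $n=1$. For $2\le n\le N$ it follows from Lemma \ref{delta}(1), since $2n+2\le n^3$. For $n>N$ it follows from the bound $|\Phi_N(u)|\le\|u\|_1\log(1+\sqrt N)$. Assertion (3) is Lemma \ref{delta}(2).

To prove (4), let $V$ be rich, with block sequence $(w_n)$. We choose $v_1<\dots<v_N$ in $V$ and a special sequence $(z_j)$ by induction. At step $j$, put $k_j=\sigma(z_1,\dots,z_{j-1})$. Lemma \ref{sets}(2), applied to a tail of $(w_n)$, gives $v_j\in V$ supported after the preceding vectors, with $|v_j|\in A_{k_j}$. One of the four sequences $(\pm\operatorname{Re}v_j)^+$, $(\pm\operatorname{Im}v_j)^+$ has sum at least $1/4$. Let $v_j'$ be the restriction of $v_j$ to the support of that sequence, and let $v_j''=v_j-v_j'$. Then $|\sum_iv_j'(i)|\ge1/4$. After multiplying $v_j,v_j',v_j''$ by the same scalar of modulus one, we may assume that
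\begin{equation}\label{mass}
\sum_iv_j'(i)\text{ is real and at least }\tfrac14 .
\end{equation}
Choose a rational vector $z_j$ with $\frac12|v_j'|\le z_j\le|v_j'|$. Both $z_j$ and $|v_j''|$ belong to $A_{k_j}$, and their supports are disjoint. This completes the step.

Put $v'=\frac1N\sum v_j'$ and $v''=\frac1N\sum v_j''$. Since $|v'|^{1/2}\le(2/N)^{1/2}\sum\sqrt{z_j}$ and $(z_j)$ is special, Lemma \ref{size}(2) applies to $v'$. Together with \eqref{mass} it gives
\begin{equation}\label{big}
|\Phi_N(v')|\ge\tfrac18\log N-2 .
\end{equation}

Now let $(\tilde z_i)$ be any special sequence, and put $l_i=\sigma(\tilde z_1,\dots,\tilde z_{i-1})$. The numbers $l_i$ are distinct, so for fixed $j$ at most one of them equals $k_j$. Therefore
\[
\sum_i\langle|v_j|^{1/2},\sqrt{\tilde z_i}\rangle\le1+N\eta\le2 .
\]
Next consider the $N^2$ numbers $\langle|v_j''|^{1/2},\sqrt{\tilde z_i}\rangle$. Those with $k_j\ne l_i$ are at most $\eta$. If $k_j=l_i$, then $i=j$ and the two special sequences agree before place $j$. If they also agree at place $j$, the number is zero. So among the pairs with $k_j=l_i$, only the first place where the sequences differ can contribute, and it contributes at most $1$. Thus
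\[
\sum_i\langle|v''|^{1/2},\sqrt{\tilde z_i}\rangle\le N^{-1/2}(1+N^2\eta)\le1 .
\]
It follows that $\tn{|v_j|^{1/2}}\le2$ and $\tn{|v''|^{1/2}}\le1$. By Lemma \ref{size}(1),
\begin{equation}\label{small}
|\Phi_N(v_j)|\le2,\qquad|\Phi_N(v'')|\le1 .
\end{equation}
Finally, $|\Delta_N(v',v'')|\le2\log6<4$ by Lemma \ref{delta}(1), and
\[
\frac1N\Delta_N(v_1,\dots,v_N)=\frac1N\sum_j\Phi_N(v_j)-\Phi_N(v')-\Phi_N(v'')+\Delta_N(v',v'').
\]
By \eqref{big} and \eqref{small}, the right side has modulus at least $\frac18\log N-9\ge\frac1{10}\log N$.
\end{proof}

\section{The main construction}

We now prove Theorem \ref{tw}. Choose integers $N_1<N_2<\cdots$, with $\log N_1\ge400$, such that the numbers $c_m=m!/\log N_m$ satisfy
\begin{gather}
c_m\le2^{-m},\qquad c_m\log N_l\le2^{-m}\quad(l<m),\label{c1}\\
6\min(c_m\log n,\ m!)\le2^{-m}(\phi(n)-1)\quad(n\ge2).\label{c2}
\end{gather}
At stage $m$, every sufficiently large $N_m$ will do. Indeed, $6\,m!\le2^{-m}(\phi(n)-1)$ for all but finitely many $n$, and the finitely many remaining requirements hold once $c_m$ is small.

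Define a homogeneous map $\Omega:c_{00}\to E$ by
\[
\Omega(u)=\sum_{m=1}^\infty c_m\Phi_{N_m}(u)\,d_m .
\]
The series converges absolutely: if $u$ has $s\ge1$ nonzero coordinates, then $|\Phi_{N_m}(u)|\le(1+6\log s)\|u\|_1$ by Proposition \ref{scalar}(1) and (2). Following the twisted sum construction of \cite{K78,Ri}, we equip $Y_{00}=E\oplus c_{00}$ with
\[
\|(\xi,u)\|_0=\|\xi-\Omega(u)\|_E+\|u\|_1 .
\]
We identify $\xi\in E$ with $(\xi,0)$. For $y_i=(\xi_i,u_i)$ and $\xi\in E$, the triangle inequalities in $E$ and $\ell_1$ give
\begin{equation}\label{basic}
\Bigl\|\sum_{i=1}^ny_i-\xi\Bigr\|_0\le\sum_{i=1}^n\|y_i\|_0+\Bigl\|\sum_{l=1}^\infty c_l\Delta_{N_l}(u_1,\dots,u_n)d_l-\xi\Bigr\|_E .
\end{equation}
Take $\xi=0$. Proposition \ref{scalar}(2) and \eqref{c2} show that $\|\cdot\|_0$ satisfies \eqref{phi}; in particular it is a quasi-norm. Proposition \ref{scalar}(3) and $\sum c_l\le1$ show that
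\begin{equation}\label{type}
\mathbb E\Bigl\|\sum_{i=1}^n\varepsilon_iy_i\Bigr\|_0\le5\sum_{i=1}^n\|y_i\|_0 .
\end{equation}

Let $Y$ be the completion of $Y_{00}$, with the quasi-norm
\[
\|y\|=\inf\bigl\{\limsup_k\|y_k\|_0:\ y_k\in Y_{00},\ y_k\to y\bigr\}.
\]
This quasi-norm satisfies \eqref{phi}, and $\frac12\|y\|_0\le\|y\|\le\|y\|_0$ on $Y_{00}$. The space $Y$ is separable and contains $E$ as a closed subspace.

The map $(\xi,u)\mapsto u$ extends to an operator $\pi:Y\to\ell_1$. It is onto: any $u\in\ell_1$ is a sum $\sum u_k$ with $u_k\in c_{00}$ and $\|u_k\|_1=O(4^{-k})$, and then $\sum(\Omega(u_k),u_k)$ converges by \eqref{geom}. Its kernel is $E$: if $(\xi_k,u_k)\to y$ and $\pi y=0$, then $(\Omega(u_k),u_k)\to0$, so $y$ is the limit of the vectors $\xi_k-\Omega(u_k)\in E$. In particular, $\pi^{-1}(c_{00})=Y_{00}$.

The next lemma shows that a sum of $N_m$ bounded vectors is governed by the $m$th term of $\Omega$.

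\begin{lemma}\label{line}
Let $y_1,\dots,y_{N_m}\in Y_{00}$ satisfy $\|y_j\|_0\le C$, and put
\[
\alpha=\frac{\Delta_{N_m}(\pi y_1,\dots,\pi y_{N_m})}{N_m\log N_m}.
\]
Then $|\alpha|\le6C$ and $\|\theta_m\sum_jy_j-\alpha d_m\|_0\le19C/m$.
\end{lemma}

\begin{proof}
The bound on $\alpha$ follows from Proposition \ref{scalar}(2). Apply \eqref{basic} with $\xi=m!\,N_m\alpha d_m$, which is exactly the term $l=m$ of the series there. By Proposition \ref{scalar}(2) and \eqref{c1}, the norms of the other terms add up to at most
\[
6CN_m\Bigl(\sum_{1\le l<m}l!+\sum_{l>m}c_l\log N_m\Bigr)\le6CN_m\bigl(2(m-1)!+1\bigr)\le18CN_m(m-1)! .
\]
Hence $\|\sum_jy_j-\xi\|_0\le19CN_m(m-1)!$. Now multiply by $\theta_m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tw}]
It remains to verify (a) and (b).

(a) Replace each $y_{m,j}$ by a vector of $Y_{00}$ within distance $4^{-j}$. The array stays bounded, and by \eqref{geom} the vector $\theta_m\sum_jy_{m,j}$ moves by at most $\theta_m$. Now apply Lemma \ref{line}.

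(b) After passing to a subsequence, we may assume that $(\pi y_n)$ converges coordinatewise and that $\|\pi y_n-\pi y_k\|_1\ge\beta>0$ for $n\ne k$. The vectors
\[
s_n=\frac{y_{2n}-y_{2n-1}}{\|\pi y_{2n}-\pi y_{2n-1}\|_1}
\]
form a bounded sequence in $(2/\beta)\Gamma$. Their images $\pi s_n$ have norm one and tend to zero coordinatewise. Passing to a subsequence of $(s_n)$, we find a normalized block sequence $(u_n)$ with $\|u_n-\pi s_n\|_1\to0$. Since $\pi$ is open, there are $t_n\in Y$ with $\pi t_n=u_n$ and $t_n-s_n\to0$. Passing to a subsequence once more, we may assume $\|t_n-s_n\|\le4^{-n}$. By \eqref{geom},
\begin{equation}\label{pert}
\Bigl\|\sum_na_n(t_n-s_n)\Bigr\|\le1\qquad\text{whenever }(a_n)\in c_{00},\ \sum|a_n|\le1 .
\end{equation}
The vectors $t_n$ lie in $Y_{00}$, and $C=\sup_n\|t_n\|_0$ is finite. Put
\[
V=\Bigl\{\sum_na_nu_n:\ (a_n)\in c_{00},\ \sum_n|a_n|=1,\ \Bigl\|\sum_na_nt_n\Bigr\|_0\le5C\Bigr\}.
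\]
This set is rich, with $w_n=|u_n|$. Indeed, given convex coefficients $a_n$, inequality \eqref{type} provides signs with $\|\sum\varepsilon_na_nt_n\|_0\le5C$. The vector $\sum\varepsilon_na_nu_n$ then belongs to $V$ and has modulus $\sum a_nw_n$.

For each $m$, choose $v_{m,1},\dots,v_{m,N_m}\in V$ by Proposition \ref{scalar}(4) with $N=N_m$. If $v_{m,j}=\sum a_nu_n$, use the same coefficients to define $t_{m,j}=\sum a_nt_n$ and $s_{m,j}=\sum a_ns_n$. Then $\pi t_{m,j}=v_{m,j}$ and $\|t_{m,j}\|_0\le5C$. Lemma \ref{line} gives scalars $\alpha_m$ with
\[
|\alpha_m|\ge\tfrac1{10},\qquad\theta_m\sum_jt_{m,j}-\alpha_md_m\longrightarrow0 .
\]
By \eqref{pert} we have $\|t_{m,j}-s_{m,j}\|\le1$, so the array $(s_{m,j})$ is bounded. Inequality \eqref{pert} also applies to the average of these differences over $j$, and yields
\[
\Bigl\|\theta_m\sum_j(t_{m,j}-s_{m,j})\Bigr\|\le\frac1{m!}.
\]
Hence $y_{m,j}=s_{m,j}/\alpha_m$ is a bounded array in $(20/\beta)\Gamma$ with $\theta_m\sum_jy_{m,j}-d_m\to0$.
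\end{proof}

This completes the proofs of Theorems \ref{main}, \ref{atomic} and \ref{ops}.

\section{Concluding remarks}

Every infinite-dimensional subspace of $L$, closed or not, has trivial dual, because the kernel of a continuous functional on it is dense. This answers Pe\l czy\'nski's question in the form given in \cite{Re}. Also, any linearly independent sequence of finite-dimensional subspaces $V_n\subset L$ with $\dim V_n\to\infty$ has Reese's property. Whether that property can occur in a quasi-Banach space was another question left open in \cite{K95}.

A space is \emph{minimal} if it has no strictly weaker Hausdorff vector topology. Following Drewnowski \cite{D}, it is \emph{quotient minimal} if all its Hausdorff quotients are minimal. It is \emph{rigid} if its only operators are the scalars; rigid quasi-Banach spaces were constructed by Kalton and Roberts \cite{KR}.

\begin{theorem}
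The space $L$ is quotient minimal. Its nonzero Hausdorff quotients are the spaces $L/G$ with $G$ finite-dimensional. These are atomic and rigid, and distinct subspaces $G$ give non-isomorphic spaces.
\end{theorem}

\begin{proof}
Every proper closed subspace $G$ of $L$ is finite-dimensional, and taking inverse images shows that $L/G$ is atomic. An atomic space contains no basic sequence, since the even terms of one would span a proper closed subspace. A quasi-Banach space with no basic sequence is minimal \cite{K74,KS}. So $L$ is quotient minimal.

Let $U:L/G_1\to L/G_2$ be an operator, where $G_1,G_2$ are finite-dimensional, and let $q_i:L\to L/G_i$ be the quotient maps. Theorem \ref{ops}(1) gives $Uq_1=\lambda q_2$. If $G_1=G_2$, this says that $U$ is scalar. If $U$ is an isomorphism, then $\lambda\ne0$, and comparing kernels gives $G_1=G_2$.
\end{proof}

With $E$ finite-dimensional, Theorem \ref{tw} recovers Theorems 1.1 and 5.5 of \cite{K95}. For general $Z$, however, no finite-dimensional $L$ can serve in Theorem \ref{main}. For example, every twisted sum of a finite-dimensional space and $\ell_2$ is locally convex \cite{K78}.

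If $\phi(n)\le1+\log n$, our spaces have an equivalent $p$-norm for every $p<1$. Indeed, suppose $\sum\|x_i\|^p\le1$ and the $\|x_i\|$ decrease. Then the sum over $2^k\le i<2^{k+1}$ has quasi-norm at most $(1+k)2^{k(1-1/p)}$, and the Aoki--Rolewicz theorem bounds the whole sum. Our method gives no example far from local convexity, and we have not been able to extend Theorem \ref{main}, with \eqref{phi} omitted, to all separable quasi-Banach spaces $Z$.

\begin{problem}
Let $0<p<1$. Is $\ell_p$ a quotient of a quasi-Banach space that contains no basic sequence?
\end{problem}

\end{document}
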